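\documentclass[12pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem*{mainagain}{Theorem \ref{thm:main}}
\newtheorem{claim}{Claim}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}\newtheorem{remark}{Remark}
\theoremstyle{definition}\newtheorem{definition}{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Hy}{\mathbb H}
\newcommand{\cD}{\mathcal D}
\newcommand{\Stab}{\operatorname{Stab}}
\newcommand{\QI}{\operatorname{QI}}
\newcommand{\dist}{\operatorname{dist}}
\def\ga{\gamma}
\def\Ga{\Gamma}
\def\De{\Delta}
\def\Si{\Sigma}
\def\geo{\partial_{\infty}}
\def\tits{\partial_{Tits}}
\def\interior{\operatorname{int}}
\def\pihalf{\frac{\pi}{2}}
\def\tangle{\angle_{Tits}}

\begin{document}

\title{A coarse obstruction to the smoothability of Gromov's
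branched coverings by quasi-isometric rigidity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A finite covering $V$ of the square of a closed hyperbolic surface,
branched over the diagonal, has a singular metric of nonpositive curvature.
Stadler proved that it has no smooth one.
We show that the universal covering of $V$ is not even quasi-isometric
to a Hadamard manifold with cocompact isometry group.
The reason is a rigidity theorem: every finitely generated group
quasi-isometric to $\pi_1(V)$ is virtually isomorphic to it.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper shows that the non-smoothability of certain nonpositively curved
4-manifolds is forced by their large scale geometry alone.
Let $\Si$ be a closed oriented hyperbolic surface, and let
$\beta:V\to\Si\times\Si$ be a connected finite covering branched over the
diagonal $\De$. As in \cite[Section 4]{St}, all of $\beta^{-1}(\De)$ is
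singular: there $\beta$ has the local form $(z,w)\mapsto(z,w^k)$ with
$k\geq2$. The order $k$ may vary from one component to another,
and $\beta$ need not be Galois.
Atiyah's surface bundles of nonzero signature \cite{A} are examples.
The pull-back of the product metric makes the universal covering $X$ of $V$
a CAT(0) space with a geometric action of $\Ga=\pi_1(V)$.

Solving an exercise of Gromov \cite{BGS}, Stadler \cite{St} showed that
$\Ga$ acts geometrically on no Hadamard 4-manifold.
Non-smoothable examples of other kinds had been found by Davis and
Januszkiewicz in dimensions $\geq5$ \cite{DJ}, and by Davis, Januszkiewicz
and Lafont in dimension 4 \cite{DJL}.
A recent account of the smoothing problem for branched coverings is given
in \cite{CLMM}. For the manifolds $V$ we know of no result beyond Stadler's.
His proof moves a configuration of flats from $X$ to a second space by means
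of the flat torus theorem and a splitting theorem, and so it needs the
same group to act on both spaces. We remove this requirement.

\begin{theorem}\label{thm:main}
The space $X$ is not quasi-isometric to any Hadamard manifold with cocompact
isometry group. In particular, no closed Riemannian manifold of nonpositive
sectional curvature has fundamental group quasi-isometric to $\pi_1(V)$.
\end{theorem}

The second assertion persists for the product of $V$ with any closed
nonpositively curved Riemannian manifold (Corollary~\ref{cor:prod}).
In general, obstructions to nonpositive curvature do not survive
quasi-isometries. For instance, the unit tangent bundle of $\Si$ has no
nonpositively curved metric, although its fundamental group is
quasi-isometric to that of $\Si\times S^1$.
Theorem~\ref{thm:main} is obtained by combining Stadler's theorem with the
following result, whose proof occupies most of the paper.

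\begin{theorem}[Quasi-isometric rigidity]\label{thm:rigid}
Let $\Lambda$ be a finitely generated group quasi-isometric to $\pi_1(V)$.
Then a finite index subgroup of $\Lambda$ maps with finite kernel onto a
finite index subgroup of $\pi_1(V)$.
\end{theorem}

The proof rests on the convex product subsets of $X$ which come from
cutting $\Si$ into two subsurfaces. They were used in \cite{St}, and we call
them blocks. The main point is that every self-quasi-isometry of $X$ permutes
the blocks, although a priori it need not even preserve flats.
We first prove this for limits of the quasi-isometry along a periodic
geodesic which fills one of the two subsurfaces. The Tits boundary near the
endpoint of such a geodesic is so simple that the conclusion can be carried
back to the original map. It follows that quasi-isometries act on the set of
simple closed geodesics of $\Si$, and then that each of them is determined by
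finitely many data.

Our tool for quasi-flats is the work of Kleiner and Lang \cite{KL}.
The general plan of passing from flats to product subsets and then to a
combinatorial pattern follows \cite{KaL,BKS}, and the final counting of cosets
is in the manner of Schwartz \cite{Sch}.

\section{Preliminaries}

Our reference for CAT(0) spaces is \cite{BH}. In this section $X$ may be any
proper CAT(0) space with a cocompact group of isometries $\Ga$ which contains
a 2-flat but no 3-flat. Flats and quasi-flats are always 2-dimensional, and
a {\em line} is a complete geodesic.
In a $K$-quasi-isometry or $K$-quasi-flat all constants are at most $K$.
After a bounded perturbation and a controlled increase of $K$, we may take
these maps to be $K$-Lipschitz, so that the Arzel\`a--Ascoli theorem applies.

\subsection{Limit circles of quasi-flats}

The Tits boundary $\tits X$ is a CAT(1) space whose compact subsets have
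dimension $\leq1$ \cite[Theorems A and C]{K}. An open ball $B(\nu,\pi)$ in it
is contractible, and hence contains no embedded circle.
An arc in this ball therefore lies in the union of the two segments from
$\nu$ to its endpoints. In particular,
\begin{equation}\label{eq:arc}
\text{every compact arc in $B(\nu,\pi)$ is shorter than $2\pi$.}
\end{equation}
It also follows that embedded circles are closed local geodesics of length
$\geq2\pi$, and that a finite union of them is a finite graph.

\begin{proposition}[Kleiner--Lang]\label{prop:KL}
Let $Q\subset X$ be a $K$-quasi-flat with limit set $\geo Q$.

(i) $\geo Q$ is an embedded circle in $\tits X$. The set $Q$ and the geodesic
cone over $\geo Q$ from a base point lie within sublinear distance of each
other.

(ii) For $\epsilon>0$ there is $r=r(X,K,\epsilon)$ such that, if $q,x\in Q$
and $\dist(q,x)\geq r$, then $x$ lies within $\epsilon\dist(q,x)$ of a ray
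from $q$ to a point of $\geo Q$.

(iii) If $\geo Q$ has length $2\pi$, then it bounds a flat at Hausdorff
distance at most $D=D(X,K)$ from $Q$.
\end{proposition}

See Theorems 1.4, 1.5 and 1.10 of \cite{KL} and the paragraph preceding
Theorem 1.5. It is stated there that the Euclidean cone over $\geo Q$ is
bilipschitz to $\R^2$. Since $\tits X$ is locally a tree, $\geo Q$ is then a
circle. The flat in (iii) exists by \cite[Proposition 2.1]{L}, and the uniform
bound goes back to \cite{LS}. We call the sets $\geo Q$ {\em limit circles}.

\subsection{Quasi-isometry invariance of vertices and edges}

\begin{definition}
A {\em vertex} is a point of valence $\geq3$ in some finite union of limit
circles. An {\em edge} is an arc of a limit circle whose endpoints are
vertices and whose interior points are not.
\end{definition}

Let $X_\omega$ be an ultralimit of the spaces $\frac1nX$ with a fixed base
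point. It contains the Euclidean cone over $\tits X$. By
Proposition~\ref{prop:KL}(i), the ultralimit of a quasi-flat $Q$ is the cone
over $\geo Q$. A quasi-isometry $\Psi:X\to X$ induces a homeomorphism
$\Psi_\omega$ of $X_\omega$ which fixes the tip and maps the cone over
$\geo Q$ onto the cone over $\geo\Psi(Q)$.

In the cone over a finite union of limit circles, the non-manifold points
other than the tip form the open rays over the points of valence $\geq3$.
Thus $\Psi_\omega$ permutes the rays over the vertices. This defines a
permutation $\Psi_*$ of the vertices. Likewise, if $\alpha$ is an arc of a
limit circle between two vertices, then $\Psi_\omega$ maps the sector over
$\alpha$ onto the sector over another such arc $\Psi_*\alpha$.
The assignment $\Psi\mapsto\Psi_*$ respects composition and is insensitive to
bounded perturbations, and $\Psi_*$ respects inclusions.
In particular, it permutes the edges.

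\subsection{Limits of a quasi-flat at infinity}

The angle estimate in the next proof is a form of the $\pi$-convergence of
Papasoglu and Swenson \cite{PS}.

\begin{lemma}\label{lem:limit}
Let $q_n$ be a sequence tending to infinity in a quasi-flat $Q$.
Suppose that $\ga_n\in\Ga$, that $\ga_nq_n$ is bounded, and that $\ga_nQ$
converges to a quasi-flat $Q'$ in the pointed Hausdorff sense.
Then $\geo Q'$ bounds a flat.
\end{lemma}

\begin{proof}
Fix $o\in X$. After passing to a subsequence, $q_n\to\zeta\in\geo Q$,
$\ga_nq_n\to q$ and $\ga_no\to\nu\in\geo X$.
The maps $\ga_n|_{\geo Q}$ preserve Tits angles, so they are equicontinuous
as maps into $\geo X$ with the cone topology. We may assume that they converge
uniformly to a map $f$. Proposition~\ref{prop:KL}(ii), applied at the points
$q_n$, passes to the limit and yields $\geo Q'\subset f(\geo Q)$.

Let $\eta\in\geo Q\setminus\{\zeta\}$. Its Busemann function does not decrease
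at unit rate along the whole ray $o\zeta$. By convexity, there are $t_0$ and
$\kappa<1$ such that, for large $n$, its slope along the segment $oq_n$ is
$\geq-\kappa$ after time $t_0$. We reverse these segments, apply $\ga_n$ and
pass to the limit. The Busemann function of $f(\eta)$ then has slope
$\leq\kappa$ along the ray $q\nu$. Its asymptotic slope is
$-\cos\tangle(\nu,f(\eta))$, so $\tangle(\nu,f(\eta))<\pi$.

Hence $\geo Q'\subset B(\nu,\pi)\cup\{f(\zeta)\}$. By \eqref{eq:arc} this
circle has length $2\pi$, and Proposition~\ref{prop:KL}(iii) applies.
\end{proof}

\section{Convex product subsets of the branched covering}

From now on $X$ is the universal covering of $V$ and $\Ga=\pi_1(V)$.
We write $\Si=\Hy/\Pi$, where $\Hy$ is the hyperbolic plane.

\subsection{Flats meeting the singular set}

The map $X\to\Si\times\Si$ lifts to a 1-Lipschitz map $p:X\to\Hy\times\Hy$.
The preimage $\cD$ of $\De$ in $\Hy\times\Hy$ is the disjoint union of the
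graphs of the elements of $\Pi$. Points and lines in $S=p^{-1}(\cD)$ are called
{\em singular}, and points outside $S$ {\em regular}.
Each component of $S$ is convex and projects isometrically onto one of the
graphs. The space of directions at a singular point is the join of the circle
tangent to $S$ with a circle of length $2\pi k$, $k\geq2$.
A geodesic which is tangent to $S$ somewhere lies in $S$.

The regular set is a connected Riemannian covering of
$(\Si\times\Si)\setminus\De$. Since the latter space fibers over either
factor, we have:
\begin{equation}\label{eq:gen}
\text{$\pi_1((\Si\times\Si)\setminus\De)$ is generated by loops in which only
one coordinate moves.}
\end{equation}

A line in $\Hy\times\Hy$ is {\em oblique} if it is neither horizontal nor
vertical. Its parallel set is then a single flat.
No convex subset of $X$ is a Euclidean 3-ball, because it would contain
regular points. So $X$ has no 3-flats, and a flat is determined by its ideal
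boundary. The next lemma is a local form of the description of flats in
\cite[Section 4]{St}.

\begin{lemma}\label{lem:local}
Let $F\subset X$ be isometric to an open convex subset of $\R^2$, and let
$z\in F\cap S$ lie over the graph of $g\in\Pi$. Near $z$, the set $F\cap S$ is
a segment with $z$ in its interior. There is a line $c\subset\Hy$ such that
$p$ maps each side of this segment isometrically into $c\times gc$.
\end{lemma}

\begin{proof}
The directions of $F$ at $z$ form a closed geodesic of length $2\pi$.
If none of them were tangent to $S$, it would project to a great circle of
$S^3$ linking the branching circle once. Such a circle has no closed lift,
since $k\geq2$. So $F\cap S$ contains a segment through $z$.
Near $z$ it contains nothing else, because $S$ is locally convex and negatively
curved. The two sides project to flat half-discs bounded by an oblique segment,
and these lie in the unique flat $c\times gc$ containing that segment.
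\end{proof}

\subsection{Blocks, walls and corners}

A {\em multicurve} is a nonempty union of disjoint simple closed geodesics
in $\Si$. It is {\em splitting} if its complement has two components
$\Si_1,\Si_2$ and each of its curves borders both. Every simple closed
geodesic belongs to a splitting multicurve. (For a nonseparating one, use a
pair of pants with connected complement.)
A {\em piece} is the closure $Y\subset\Hy$ of a component of the preimage of the
complement of a multicurve. It is the convex hull of the Cantor set $\geo Y$.

A convex subset of $(\Hy\times\Hy)\setminus\cD$ lifts to $X$.
The lift is an isometric embedding, because local geodesics in $X$ are
geodesics, and it extends to the closure. We denote such lifts by their images
under $p$. The order of the two factors will be ignored when it plays no role.

\begin{definition}
A {\em block} is a lift of $Y_1\times Y_2$, where $Y_1,Y_2$ are pieces over the
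two sides $\Si_1,\Si_2$ of a splitting multicurve.
Let $c$ be a simple closed geodesic.
A {\em corner} over $c$ is a flat $l_1\times l_2$ in a block such that both
$l_i$ are boundary lines covering $c$.
A {\em wall} over $c$ is a lift of $Y\times l$ or $l\times Y$, where $l$ covers
$c$ and $Y$ is a piece of $\Si\setminus c$.
A {\em slab} is a wall or a subset $Y_1\times l$ of a block, with $l\subset Y_2$
a line. Its {\em ends} are the ideal points $l^\pm$ of its line factor.
\end{definition}

The stabilizer of a block in $\Ga$ acts on it as a finite index subgroup of
$\Stab_\Pi(Y_1)\times\Stab_\Pi(Y_2)$.
The blocks and walls whose multicurves have length below a given bound form a
locally finite $\Ga$-invariant family.

The Tits boundary of a block is the complete bipartite graph on $\geo Y_1$ and
$\geo Y_2$. We call its arcs of length $\pihalf$ between these two sets
{\em sides}. All points of $\geo Y_i$ are vertices, but a side need not be an
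edge. The boundary of a slab $Y\times l$ is the union of the semicircles
$l^+\eta\, l^-$, $\eta\in\geo Y$.

By extending $c$ to a splitting multicurve, one sees that every singular line
over $c$ lies in a corner, and that the corners in a wall $Y\times l$ are
exactly the products of $l$ with the boundary lines of $Y$.
The singular points of a corner form a periodic family of parallel lines.

\begin{lemma}\label{lem:corner}
If $L$ is a singular line in a corner $F$, then there is a corner $F_1$ with
$\geo F\cap\geo F_1=\geo L$. Consequently, every semicircle in $\geo F$ has
at least two interior vertices.
\end{lemma}

\begin{proof}
Composing $p$ with an element of $\Pi\times\Pi$, we may assume that $p(L)$
lies in the diagonal. Then $F=l\times l$ lies in a block $Y_1\times Y_2$ whose
factors are on opposite sides of $l$. Let $F_1$ be the corner through $L$ in a
lift of $Y_2\times Y_1$.

The convex set $F\cap F_1$ is a union of lines parallel to $L$.
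Suppose that it contains a half-plane. Then it contains a short segment crossing
a singular line. Push this segment, with fixed endpoints, into the interior of
each of the two blocks. The two resulting paths form a small loop which projects
to a meridian of $\cD$. This is impossible, as $k\geq2$.
So $\geo F\cap\geo F_1=\geo(F\cap F_1)=\geo L$.

The two points of $\geo L$ are therefore vertices. Together with the endpoints
of the factors, they give three antipodal pairs of vertices on $\geo F$.
\end{proof}

\subsection{Parallel sets}

\begin{lemma}\label{lem:par}
Let $L\subset X$ be a line.

(i) Suppose that $L$ is singular. If it lies over a non-closed geodesic of $\Si$,
it bounds only finitely many flat half-planes. If it lies over a closed
non-simple geodesic, it bounds none.

(ii) Suppose that $L$ bounds at least three flat half-planes and is not parallel
to a singular line. Then its parallel set is a lift of $\overline U\times l$,
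where $l\subset\Hy$ is a line and $U$ is a component of
$\Hy\setminus\overline{\Pi l}$.
\end{lemma}

\begin{proof}
(i) Let $p(L)$ be the graph of $g|_c$, where $c\subset\Hy$ is a line.
Near $L$, a half-plane bounded by $L$ is one of the $2k$ lifts of the two sides
of $p(L)$ in $c\times gc$. Follow a ray in the half-plane orthogonal to $L$.
Until it meets $S$ again, the half-plane continues to project into $c\times gc$.
If it meets $S$ over the graph of $g'$, then $g'\neq g$, and
Lemma~\ref{lem:local} gives $g'c=gc$.

If $c$ is not periodic, this cannot happen, and each half-plane is determined
by its germ along $L$. If $c$ covers a closed non-simple geodesic, then on both
sides of $p(L)$ the flat $c\times gc$ has a point of $\cD$ which is closer to
$p(L)$ than the graphs of all such $g'|_c$. So there is no half-plane.

(ii) Write the parallel set as $Z\times\R$. Every line $\{z\}\times\R$ has a
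regular point. Near this point, $p$ embeds $Z\times\R$ into the parallel set of
a line in $\Hy\times\Hy$. Hence $Z$ is locally isometric to convex subsets of
$\Hy$, and its dimension is locally constant. As $Z$ has at least three ideal
points, it is not an interval. So it develops isometrically onto a convex subset
of $\Hy$ with nonempty interior, and the $\R$-direction is horizontal or vertical
at every regular point.

Suppose that $(z,t)$ is singular, with $z\in\interior Z$. Apply
Lemma~\ref{lem:local} to $e\times\R$, where $e\subset Z$ is an open segment
through $z$. For small $\epsilon>0$ the point $(z,t+\epsilon)$ is regular, and
near it $e\times\R$ projects into a flat $c\times gc$. Here $g$ is determined by
$p(z,t)$, and $c$ is then determined by the horizontal or vertical segment
$p(\{z\}\times[t,t+\epsilon])$. So this flat does not depend on $e$, which is
absurd, since $p$ is a local isometry at regular points.

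Thus $\interior Z\times\R$ is regular and projects isometrically onto a set
$U_0\times l$, with $U_0$ open and disjoint from $\Pi l$. The component $U$ of
$\Hy\setminus\overline{\Pi l}$ containing $U_0$ is convex, and $U\times l$ lifts.
Hence $U_0=U$.
\end{proof}

In particular, a wall is the full parallel set of its line factor, and is
determined by its ends.

\begin{lemma}\label{lem:findblock}
Let $L$ be a line with parallel set $Z\times\R$. Suppose that $\geo Z$ is
uncountable and that $L$ is not parallel to a line in a corner.
Then there are a block $Y_1\times Y_2$ and a line $l\subset Y_2$ such that
the slab $Y_1\times l$ consists of lines parallel to $L$, and
$\geo Z\setminus\geo Y_1$ is countable.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:par}(i), a singular line parallel to $L$ would lie over a
simple closed geodesic, and hence in a corner. So the parallel set is
$\overline U\times l$ as in Lemma~\ref{lem:par}(ii). Let $G=\Stab_\Pi(U)$.
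The surface $U/G$ embeds in $\Si$ and has finite area.
The set $\geo U$ cannot accumulate at a point outside the limit set of $G$,
since infinitely many disjoint ideal triangles near such a point would embed
in $U/G$. Thus all but countably many points of $\geo U$ are limit points
of $G$. In particular, $G$ is non-elementary.

Let $Y_1\subset\overline U$ be the convex hull of the limit set. The convex core
$Y_1/G$ has finite area and no cusps, so it is compact. Its interior embeds as
an open subset $\Si_1\subset\Si$. Hence $Y_1$ is a piece.
The line $l$ projects into a component $C$ of $\Si\setminus\Si_1$, which is a
simple closed geodesic or a compact subsurface with geodesic boundary.
In the first case $\overline U\times l$ would be a wall, and would contain a
corner. In the second case $\Si\setminus C$ is connected, contains $\Si_1$ and
misses the image of $l$. By the definition of $Y_1$ it equals $\Si_1$.
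So $\partial C$ is splitting, and we take for $Y_2$ the piece over
$\interior C$ which contains $l$.
\end{proof}

\subsection{The Tits boundary near a filling point}

Let $P=Y_1\times Y_2$ be a block. A line $d\subset Y_i$ is {\em filling} if it
covers a closed geodesic in $\Si_i$ which cuts $\Si_i$ into discs and boundary
collars. Its endpoints are {\em filling points} of $P$.
They are dense in $\geo Y_i$.

\begin{lemma}\label{lem:fill}
Let $\xi\in\geo Y_2$ be a filling point of $P$. The open ball $B(\xi,\pihalf)$ in
$\tits X$ lies in $\geo P$. Hence the edges at $\xi$ are exactly the sides
$\xi\eta$, $\eta\in\geo Y_1$, and every arc from $\xi$ to another vertex begins
with one of them.
\end{lemma}

\begin{proof}
Let $\xi=d^+$ for a filling line $d$, and put $E=Y_1\times d$.
The stabilizer of $E$ in $\Ga$ fixes $\xi$ and acts cocompactly on $E$.
Choose $\delta>0$ so that the product of the open $2\delta$-neighborhoods of
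$Y_1$ and $d$ misses $\cD$. We regard this product as a neighborhood of $E$
in $X$.

Suppose that $\zeta\notin\geo E$ and $\phi=\tangle(\xi,\zeta)<\pihalf$.
Let $\rho$ be a ray in $E$ asymptotic to $\xi$. Let $z_n$ be the point at
distance $\delta$ from $E$ on the ray $\rho(n)\zeta$.
By \cite[II.9.8]{BH},
\[
\angle_{\rho(n)}(\xi,\zeta)\leq\angle_{z_n}(\xi,\zeta)\leq\phi
\qquad\text{and}\qquad \angle_{\rho(n)}(\xi,\zeta)\to\phi .
\]
Translate by the stabilizer of $E$ and pass to a subsequence, so that the pairs
$(z_n,\zeta)$ converge to $(z,\zeta')$. As $z$ is regular,
$\angle_z(\xi,\zeta')=\phi$. By lower semicontinuity,
$\tangle(\xi,\zeta')\leq\phi$. Hence the rays $z\xi$ and $z\zeta'$ bound a flat
sector of angle $\phi$ \cite[II.9.9]{BH}.

Write $z=(x,y)$. Near $z$ the sector lies in a product of two lines, the second of
which passes through $y$ and $d^+$. Since $\phi<\pihalf$, the second component of
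the direction of $z\zeta'$ is nonzero and points to $d^+$.
Now the second component of the segment $\rho(n)z_n$ is a geodesic in $\Hy$
starting on $d$, and the angle between its final direction and the direction to
$d^+$ tends to zero. By hyperbolic trigonometry, the distance from its endpoint
to $d$ tends to zero. Thus $y\in d$ and $\dist(x,Y_1)=\delta$.

Let $r$ be the unit speed ray in $\Hy$ from $x$ given by the first component of
the direction of $z\zeta'$. The segments $\rho(n)z_n$ start in $E$, so the
convex function $\dist(r(s),Y_1)$ has nonnegative derivative at $s=0$.
In $\Hy$ this forces it to be unbounded. As $d$ is filling, the component of
$\Hy\setminus\Pi d$ containing $Y_1$ and $x$ lies within finite distance of $Y_1$.
Hence $r$ meets $\Pi d$ at a first time $s_0>0$.

Parametrize $d$ with $d(0)=y$, and the sector by
$\{(s,t):0\leq s\leq t\tan\phi\}$. For $s<s_0$ the points $(r(s),d(t))$ miss
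$\cD$. Geodesics do not branch at regular points, so this part of the sector is
regular, and $p(s,t)=(r(s),d(t))$ for $s\leq s_0$.
Since $d$ is periodic, the set of $t$ with $(r(s_0),d(t))\in\cD$ is discrete and
unbounded above. We obtain a singular interior point $(s_0,t)$ of the sector.
A singular segment through it can neither enter $\{s<s_0\}$ nor lie in
$\{s=s_0\}$. This contradicts Lemma~\ref{lem:local}.
\end{proof}

\section{Quasi-isometry invariance of the product subsets}

Let $\Psi:X\to X$ be a $K$-quasi-isometry.
We say that $\Psi$ {\em carries} a flat $F$ to a flat $F'$ if
$\geo\Psi(F)=\geo F'$. Then $\Psi(F)$ is $D$-Hausdorff close to $F'$ by
Proposition~\ref{prop:KL}(iii). This uniformity gives the following
{\em closure property}: the flats which are carried to flats in a given closed
set form a family which is closed under pointed limits.

If $C$ and $C'$ are blocks or slabs, we say that $\Psi$ carries $C$ {\em onto}
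$C'$ if it induces in this way a bijection between their flats. Every point of a
piece lies within a universal distance of a line in that piece. So $\Psi(C)$ is
then $D$-Hausdorff close to $C'$, after an increase of $D=D(K)$.

\subsection{Slabs}

\begin{lemma}\label{lem:slab}
Suppose that $\Psi$ carries the slab $Y\times l$ onto the slab $Y'\times l'$.
Then the following hold, with a constant $R=R(K,Y)$.

(i) $\Psi_*$ maps ends to ends. There is a homeomorphism $h:\geo Y\to\geo Y'$
such that $\Psi_*$ maps the semicircle through $\eta$ to the semicircle through
$h(\eta)$.

(ii) Each line $\{x\}\times l$ is mapped into the $R$-neighborhood of a line
$\{x'\}\times l'$.

(iii) The boundary lines of $Y'$ cover a multicurve of length at most $R$.
\end{lemma}

\begin{proof}
(i) The ends are the points common to the boundaries of all flats in the slab.
So they correspond under $\Psi_*$, and so do the semicircles between them.
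If flats $F_n\to F$ are carried to $F_n'$ and $F'$, then the $F_n'$ meet a fixed
ball, and each of their limits is Hausdorff close to $F'$ and thus equals $F'$.
Hence the bijection $h$ is continuous.

(ii) Each $x\in Y$ is uniformly close to all three sides of an ideal triangle in
$Y$. The three flats over these sides are carried to the flats over the sides of
an ideal triangle in $Y'$. Take for $x'$ its center.

(iii) The preceding argument shows that every point of $Y'$ is uniformly close to
the center of an ideal triangle in $Y'$, hence to a disc of fixed radius in $Y'$.
Fix a ball $\Omega\subset\Hy$ which projects onto $\Si$. Distinct
$\Pi$-translates of $Y'$ have disjoint interiors, so by comparing areas we bound
the number of those meeting $\Omega$. Each of them has boundedly many boundary
lines meeting $\Omega$, since these lines bound disjoint half-planes.
This bounds the length of the multicurve.
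\end{proof}

\subsection{Blocks}

Fix a block $P=Y_1\times Y_2$ and a filling line $d\subset Y_2$, and put
$E=Y_1\times d$.

\begin{lemma}\label{lem:straight}
If $\Psi$ carries every flat in $E$ to a flat, then it carries $P$ onto a block
$P'$, and $E$ onto a slab in $P'$.
\end{lemma}

\begin{proof}
For $\eta\in\geo Y_1$ put $\alpha_\eta=\Psi_*(d^+\eta\, d^-)$. By
Lemma~\ref{lem:fill}, $\Psi_*\eta$ is the only interior vertex of $\alpha_\eta$.
Any two of these arcs form the boundary of a flat, so each has length $\pi$.
Their endpoints $\Psi_*d^\pm$ are joined by a line $L$, and each $\alpha_\eta$ is
the ideal boundary of a half-plane bounded by $L$.

Conversely, let $\alpha$ be any arc of length $\pi$ between $\Psi_*d^+$ and
$\Psi_*d^-$ in a limit circle. By Lemma~\ref{lem:fill}, $\Psi_*^{-1}\alpha$ begins
with a side $d^+\eta$. Then $\alpha$ and $\alpha_\eta$ are geodesics with the same
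endpoints and a common initial segment, so $\alpha=\alpha_\eta$. In particular,
$\alpha$ has only one interior vertex. By Lemma~\ref{lem:corner}, $L$ is not
parallel to a line in a corner.

Lemma~\ref{lem:findblock} now provides a block $P'=Y_1'\times Y_2'$ and a slab
$E'=Y_1'\times l$ whose boundary contains all but countably many $\alpha_\eta$.
Thus a dense set of flats in $E$ is carried to flats in $E'$. By the closure
property, all are. We have also seen that every semicircle between the ends of
$E'$ is some $\alpha_\eta$. Hence $\Psi$ carries $E$ onto $E'$.
The midpoint of $\alpha_\eta$ lies in $\geo Y_1'$ and is a vertex, so it is
$\Psi_*\eta$. By Lemma~\ref{lem:slab}(i), $\Psi_*$ restricts to a homeomorphism
$\geo Y_1\to\geo Y_1'$.

Consider the flats $l_1\times l_2\subset P$ such that $l_2^\pm$ are filling points
of $P$ and $\Psi_*l_1^\pm$ are filling points of $P'$. They are dense among the
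flats in $P$. By Lemma~\ref{lem:fill} for $P$, the boundary of such a flat consists
of four edges. Their images are edges at $\Psi_*l_1^\pm$, so they are sides of $P'$
by Lemma~\ref{lem:fill} for $P'$. These flats, and therefore all flats in $P$, are
carried to flats in $P'$. The same argument applies to a quasi-inverse of $\Psi$.
\end{proof}

We now remove the hypothesis.

\begin{proposition}\label{prop:block}
Every quasi-isometry $\Psi:X\to X$ carries every block onto a block.
\end{proposition}

\begin{proof}
Let $a\in\Ga$ preserve $P$, act trivially on $Y_1$ and translate $d$ towards $d^+$.
Fix $q\in E$ and put $q_n=a^nq$. Choose $\ga_n\in\Ga$ such that $\ga_n\Psi(q_n)$
is bounded, and put $\Psi_n=\ga_n\Psi a^n$. Every subsequence of $(\Psi_n)$
subconverges to a $K$-quasi-isometry $\Psi_\infty$.

Each flat $F\subset E$ is $a$-invariant, so $\Psi_n(F)=\ga_n\Psi(F)$.
By Lemma~\ref{lem:limit}, $\Psi_\infty$ carries $F$ to a flat.
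By Lemma~\ref{lem:straight}, it carries $P$ onto a block $P_\infty$, and $E$ onto a
slab $E_\infty\subset P_\infty$. By Lemma~\ref{lem:slab}(iii), the blocks $P_\infty$
arising from all such limits belong to one locally finite $\Ga$-invariant family
$\mathcal B$.

\medskip
{\em Step 1: a candidate for the image.}
By compactness, for every $r$ and all large $n$ there is a block $P_n\in\mathcal B$
which is $(D+1)$-close to $\Psi(P)$ in the ball $B(\Psi(q_n),r)$.
This means that the part of either set in the ball lies in the
$(D+1)$-neighborhood of the other.
A block is the convex hull of its flats, so distinct blocks have infinite
Hausdorff distance. Up to the action of $\Ga$, only finitely many pairs of blocks
in $\mathcal B$ come within a given distance of each other. The distances
$\dist(\Psi(q_n),\Psi(q_{n+1}))$ are bounded. Hence, for large $r$ and $n$, the
block $P_n$ is unique and equals $P_{n+1}$.
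We obtain a single block $P'=Y_1'\times Y_2'$ with $P_n=P'$ for large $n$.
Along any convergent subsequence, $\ga_nP'=P_\infty$ eventually.

\medskip
{\em Step 2: the image of $d^+$.}
Let $(x_n,y_n)$ be the point of $P'$ nearest to $\Psi(q_n)$.
Apply Lemma~\ref{lem:slab}(ii) to the limits $\Psi_\infty$. It gives a constant
$R'$ such that, for every $m$ and all large $n$, one of the two sequences
$x_n,\dots,x_{n+m}$ and $y_n,\dots,y_{n+m}$ has diameter at most $R'$.
The points $(x_n,y_n)$ form a quasi-geodesic. So for large $m$ only one coordinate
has this property, and it is the same one for $n$ and $n+1$. Say it is the first.
Then $\dist(x_0,x_n)=o(n)$, and therefore $\Psi_*d^+\in\geo Y_2'$.

\medskip
{\em Step 3: many flats in $E$ are carried to flats.}
Let $\eta'\in\geo Y_1'$ be a filling point of $P'$. We use Lemma~\ref{lem:fill}
repeatedly. The side from $\Psi_*d^+$ to $\eta'$ is an edge, so it is the image of
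a side $d^+\eta$ with $\eta\in\geo Y_1$. The side $\eta d^-$ is an edge too, so its
image is a side of $P'$ at $\eta'$. In particular, $\Psi_*d^-\in\geo Y_2'$.

Let $l\subset Y_2'$ be the line joining $\Psi_*d^\pm$. Let $B\subset\geo Y_1$ be the
set of points $\eta$ just obtained, and let $C\subset Y_1$ be the union of the lines
with both endpoints in $B$. The products of these lines with $d$ are carried to a
dense set of flats in $Y_1'\times l$. So $\Psi(C\times d)$ has finite Hausdorff
distance from $Y_1'\times l$.

\medskip
{\em Step 4: $B$ is dense.}
The set $C\times d$ is $a$-invariant. Hence $\Psi_n(C\times d)$ is uniformly
Hausdorff close to the slab $\ga_n(Y_1'\times l)$. Passing to a subsequence, we see
that $\Psi_\infty(C\times d)$ is Hausdorff close to a slab in $P_\infty$. This slab
lies in a bounded neighborhood of the slab $E_\infty$ of the same block, so it
equals $E_\infty$. Therefore $C\times d$ is Hausdorff close to $E$, and $C$ is
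Hausdorff close to $Y_1$. It follows that $B$ is dense in $\geo Y_1$.

By the closure property, $\Psi$ carries every flat in $E$ to a flat.
Now apply Lemma~\ref{lem:straight}.
\end{proof}

Since $\Psi_*$ matches the circles bounding flats in the two blocks, it maps
$\geo Y_1\cup\geo Y_2$ onto $\geo Y_1'\cup\geo Y_2'$, and sides to sides.

\subsection{Corners and walls}

\begin{lemma}\label{lem:wall}
(i) $\Psi$ carries each corner to a corner, and $\Psi_*$ matches the endpoints of
their singular lines.

(ii) $\Psi$ carries each wall onto a wall.
\end{lemma}

\begin{proof}
(i) Let $L,F,F_1$ be as in Lemma~\ref{lem:corner}. By Proposition~\ref{prop:block},
$F$ and $F_1$ are carried to flats $F'$ and $F_1'$, and $F'$ lies in a block $P'$.
The circles $\geo F'$ and $\geo F_1'$ meet exactly in the two points
$\Psi_*L^\pm$. These cut them into four arcs, any two of which have total length
$\geq2\pi$. So all four have length $\pi$. Hence $\Psi_*L^\pm$ are the endpoints of
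a line $L'\subset F'$ which bounds at least four half-planes.

These endpoints are interior to sides of $P'$, so $p(L')$ is oblique.
By Lemma~\ref{lem:par}(ii), $L'$ must be parallel to a singular line, which projects
to the graph of some $g|_c$. Then $p(F')=c\times gc$. Thus the two factors of $F'$
cover the same geodesic of $\Si$, which must belong to the multicurve of $P'$.
So $F'$ is a corner, and its singular lines are parallel to $L'$.

(ii) Let $W=Y\times l$ be a wall. By (i), applied to one corner in $W$, the points
$\Psi_*l^\pm$ are the endpoints of a factor of a corner. So they are the ends of a
wall $W'$. If $\eta$ is an endpoint of a boundary line of $Y$, then
$l^+\eta\, l^-$ consists of two sides of a block, and its image has length $\pi$.
Any two such images bound a flat, which lies in the parallel set $W'$.
These points $\eta$ are dense in $\geo Y$, so all flats in $W$ are carried to flats
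in $W'$. The same argument applies to a quasi-inverse.
\end{proof}

\begin{lemma}\label{lem:curves}
There is a permutation $\Psi_\#$ of the simple closed geodesics of $\Si$ such that
$\Psi$ carries every wall over $c$ onto a wall over $\Psi_\#c$.
\end{lemma}

\begin{proof}
The walls over $c$ form a locally finite family whose union is the preimage of
$T=(\Si\times c)\cup(c\times\Si)$. The set $T\setminus\De$ is connected, and by
\eqref{eq:gen} its fundamental group surjects onto that of
$(\Si\times\Si)\setminus\De$. So its preimage is connected, and so is the closure
of this preimage, which is the union of the walls. It therefore suffices to compare
two distinct walls over $c$ with a common point $z$.

Such a point lies over $c\times c$, and thus in a corner of each wall. The two
corners have the same image under $p$. In either one, the line through $z$ parallel
to the singular lines is entirely regular or entirely singular, and is the unique
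lift of its image through $z$. So it lies in both corners. By
Lemma~\ref{lem:wall}(i), the singular lines of the two image corners are parallel.
Hence the image corners, and the image walls, lie over the same closed geodesic.
This defines $\Psi_\#$, and a quasi-inverse provides its inverse.
\end{proof}

\section{Rigidity and non-smoothability}

\subsection{Finitely many data determine a quasi-isometry}

Let $N=2\operatorname{genus}(\Si)+2\geq6$. Represent $\Si$ as a double covering of
the sphere with $N$ branch points, and join these points by an embedded polygon.
The preimages of its sides are isotopic to nonseparating simple closed geodesics
$c_i$, $i\in\Z/N$. The curve $c_i$ meets each of $c_{i\pm1}$ once. It misses $c_j$
if $i$ and $j$ are {\em distant}, that is, neither equal nor adjacent.
The union $G_j$ of the $c_i$ with $i$ distant from $j$ is a deformation retract of
$\Si\setminus c_j$.

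Put $x_0=c_1\cap c_2$ and $y_0=c_4\cap c_5$, and fix $v\in X$ over $(x_0,y_0)$.
Through $v$ pass four walls over $c_1,c_2,c_4,c_5$.

\begin{proposition}\label{prop:trivial}
Suppose that $\Psi$ is a $K$-quasi-isometry, that $\Psi_\#$ fixes every $c_i$, and
that $\Psi_*$ fixes the eight ends of these four walls. Then $\Psi$ moves all points
of $X$ by at most a constant depending only on $K$.
\end{proposition}

\begin{proof}
For distant $i,j$, a component of the preimage of the torus $c_i\times c_j$ is a
flat, which we call {\em standard} of type $(i,j)$. It lies in one wall over $c_i$
and one over $c_j$. It also lies in a block, because $c_i$ and one of its neighbors
fill a one-holed torus disjoint from $c_j$.

In a wall $W=Y\times l$ over $c_j$, call the lifts to $Y$ of the curves in $G_j$
{\em marked lines}. Their union is connected. We say that $W$ is {\em fixed} if
$\Psi_*$ fixes its ends and the endpoints of all its marked lines. A standard flat
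is {\em fixed} if both of its walls are.

\begin{claim}\label{cl:wall}
If $\Psi_*$ fixes the ends of $W$ and the endpoints of two crossing marked lines,
then $W$ is fixed.
\end{claim}

Indeed, $\Psi$ carries $W$ onto itself. Let $h$ be the homeomorphism of $\geo Y$
from Lemma~\ref{lem:slab}(i). It agrees with $\Psi_*$ on the endpoints of marked
lines, since standard flats lie in blocks and sides go to sides. It permutes the
marked lines, since their endpoints are ends of walls and $\Psi_\#$ fixes every
$c_i$. It also permutes the boundary lines of $Y$, by Lemma~\ref{lem:wall}(i).
So $h$ descends to the circle obtained from $\geo Y$ by identifying the two
endpoints of each boundary line. It has four fixed points there, and thus preserves
the cyclic order.

The marked lines crossing a given marked line $m$ are pairwise disjoint, because
$c_{i-1}$ and $c_{i+1}$ are. They are ordered along $m$ like $\Z$, and this order
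can be read off from the circle. Hence, if $h$ fixes the endpoints of $m$ and of
one of these lines, it fixes the endpoints of all of them. The claim follows by
connectedness.

\begin{claim}\label{cl:move}
Let $F$ and $F_1$ be intersecting standard flats of types $(i,j)$ and $(i',j)$,
where $i'=i\pm1$. If $F$ is fixed, then so is $F_1$. The same holds with the factors
interchanged.
\end{claim}

The two flats lie in the same wall over $c_j$, which is fixed. So $\Psi_*$ fixes
the ends of the other wall $W_1$ of $F_1$, and the endpoints of the vertical line
$F\cap F_1$. The indices distant from both $i$ and $i'$ form a string of length
$N-4\geq2$, which contains $j$ and therefore a neighbor $j'$ of $j$. The line
$F\cap F_1$ is crossed by a vertical line over $c_{j'}$. This second line lies in
$W_1$ and also in the wall over $c_i$ containing $F$, so its endpoints are fixed.
By Claim~\ref{cl:wall}, $W_1$ is fixed. This proves Claim~\ref{cl:move}.

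\medskip
Four standard flats pass through each point over $(x_0,y_0)$. If one of them is
fixed then all are, by Claim~\ref{cl:move}, and we call the point {\em good}.
The point $v$ is good by Claim~\ref{cl:wall}.

The surface $\Si\setminus\{y_0\}$ is the union of $\Si\setminus c_4$ and
$\Si\setminus c_5$, whose intersection is connected. So its fundamental group is
generated by loops in $G_4$ and $G_5$. The analogous statement holds for
$\Si\setminus\{x_0\}$. By \eqref{eq:gen}, the group
$\pi_1((\Si\times\Si)\setminus\De)$ is generated by loops in the four graphs
\[
G_4\times\{y_0\},\quad G_5\times\{y_0\},\quad
\{x_0\}\times G_1,\quad\{x_0\}\times G_2 .
\]
A lift of such a loop runs through a sequence of standard flats, each related to
the next as in Claim~\ref{cl:move}. Since the regular set is connected, all points
over $(x_0,y_0)$ are good.

Let $w$ be one of them. The flats of types $(1,4)$ and $(2,5)$ through $w$ are
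carried to themselves, so $\Psi(w)$ is $D$-close to both. Their images under $p$
meet transversally in $p(w)$, at angles independent of $w$. Hence
$\dist(\Psi(w),w)$ is bounded in terms of $K$. The proposition follows because
the points $w$ form a net in $X$.
\end{proof}

Let $\QI(X)$ be the group of quasi-isometries of $X$ modulo bounded distance.
Proposition~\ref{prop:trivial} applies in particular to every $K$-quasi-isometry
which is trivial in $\QI(X)$. So the kernel of $\Ga\to\QI(X)$ has bounded orbits.
As $\Ga$ acts properly and is torsion-free, we may regard it as a subgroup of
$\QI(X)$.

\begin{lemma}\label{lem:cosets}
For each $K$, the $K$-quasi-isometries of $X$ lie in finitely many cosets
$\Ga f\subset\QI(X)$.
\end{lemma}

\begin{proof}
After composing with an element of $\Ga$, a $K$-quasi-isometry $\Psi$ moves $v$ by
at most the diameter of $V$. Fix a finite set of walls which contains the four
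above and one over each $c_i$. By Lemmas~\ref{lem:wall}(ii) and
\ref{lem:slab}(iii), they are carried onto walls which lie over curves of bounded
length and pass within bounded distance of $v$. There are only finitely many such
walls. So there are only finitely many possibilities for the restriction of $\Psi_*$
to the ends of the chosen walls. If $\Psi_1$ and $\Psi_2$ have the same restriction,
then $\Psi_2^{-1}\Psi_1$ is trivial in $\QI(X)$ by Proposition~\ref{prop:trivial}.
\end{proof}

\subsection{Cobounded actions}

\begin{proposition}\label{prop:action}
Let a group $G$ act isometrically and coboundedly on a metric space $M$, and let
$\Phi:M\to X$ be a quasi-isometry. Then there are a finite index subgroup
$G_0\subset G$ and a homomorphism $\rho:G_0\to\Ga$ with image of finite index such
that
\[
\sup_{g\in G_0,\ x\in M}\dist\bigl(\Phi(gx),\rho(g)\Phi(x)\bigr)<\infty .
\]
\end{proposition}

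\begin{proof}
Let $\Phi'$ be a quasi-inverse of $\Phi$. The maps $\Phi g\Phi'$ are
quasi-isometries of $X$ with uniform constants, and define a homomorphism
$\rho:G\to\QI(X)$. By Lemma~\ref{lem:cosets}, $G_0=\rho^{-1}(\Ga)$ has finite index.
The estimate is Proposition~\ref{prop:trivial} for the maps
$\rho(g)^{-1}\Phi g\Phi'$. It implies that $\rho(G_0)$ acts coboundedly on $X$, and
so has finite index in $\Ga$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rigid}]
Apply Proposition~\ref{prop:action} to the action of $\Lambda$ on itself with a word
metric. The kernel of $\rho$ has bounded orbits, so it is finite.
\end{proof}

We now use Stadler's result, in the following form \cite[Theorem 2 and Section 4]{St}:
{\em the fundamental group of a finite covering of $\Si\times\Si$ branched over the
diagonal does not act geometrically on any Hadamard 4-manifold.} We obtain:

\begin{mainagain}
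The space $X$ is not quasi-isometric to any Hadamard manifold with cocompact
isometry group. In particular, no closed Riemannian manifold of nonpositive
sectional curvature has fundamental group quasi-isometric to $\pi_1(V)$.
\end{mainagain}

\begin{proof}
Suppose that $M$ is such a Hadamard manifold, and apply
Proposition~\ref{prop:action} to its isometry group. The kernel of $\rho$ has
bounded orbits, and hence a fixed point. The displacement functions of its elements
are bounded and convex, hence constant. So the kernel is trivial.

Thus the finite index subgroup $\Ga_0=\rho(G_0)$ of $\Ga$ acts on $M$. The action is
cocompact, and it is proper by the estimate in Proposition~\ref{prop:action}.
As $\Ga_0$ is torsion-free, $M/\Ga_0$ is a closed aspherical manifold homotopy
equivalent to $V_0=X/\Ga_0$. So $\dim M=4$. But $V_0\to\Si\times\Si$ is again a
finite covering branched over the diagonal, in contradiction to Stadler's result.
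\end{proof}

\begin{corollary}\label{cor:prod}
If $M_1$ and $M_2$ are closed Riemannian manifolds of nonpositive sectional
curvature, then $\pi_1(V\times M_1)$ is not quasi-isometric to $\pi_1(M_2)$.
\end{corollary}

\begin{proof}
Kapovich, Kleiner and Leeb \cite[Theorem B]{KKL} consider products of a Euclidean
space with finitely many spaces of what they call coarse type I or II. They show that
if two such products are quasi-isometric, then so are their non-Euclidean factors,
after reordering. They also show that two kinds of spaces have one of these types:
the non-Euclidean de Rham factors of universal coverings of closed nonpositively
curved manifolds, and the proper cocompact CAT(0) spaces with at least three ideal
points and a periodic line bounding no flat half-plane.

By Lemma~\ref{lem:par}(i), $X$ is of the second kind. If the corollary failed, $X$
would therefore be quasi-isometric to a de Rham factor of $\widetilde M_2$.
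Such a factor has cocompact isometry group, contrary to Theorem~\ref{thm:main}.
\end{proof}

\begin{remark}
Smoothness enters only in the second paragraph of the proof of
Theorem~\ref{thm:main}. The same argument shows that a finite index subgroup of $\Ga$
acts geometrically on every proper, geodesically complete CAT(0) space which has
cocompact isometry group and is quasi-isometric to $X$.
We make no claim about Hadamard manifolds whose isometry group is not cocompact.
\end{remark}

\begin{thebibliography}{CLMM}

\bibitem[A]{A} M.~F. Atiyah,
{\em The signature of fibre-bundles},
in: Global Analysis (Papers in Honor of K. Kodaira), Univ. Tokyo Press, 1969.

\bibitem[BGS]{BGS} W. Ballmann, M. Gromov, V. Schroeder,
{\em Manifolds of nonpositive curvature}, Birkh\"auser, 1985.

\bibitem[BKS]{BKS} M. Bestvina, B. Kleiner, M. Sageev,
{\em The asymptotic geometry of right-angled Artin groups, I},
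Geom. Topol. 12 (2008).

\bibitem[BH]{BH} M. Bridson, A. Haefliger,
{\em Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem[CLMM]{CLMM} H. Cho, J.-F. Lafont, N. Miller, B. Minemyer,
{\em Codimension two complements in hyperbolic products}, arXiv:2611.30926.

\bibitem[DJ]{DJ} M. Davis, T. Januszkiewicz,
{\em Hyperbolization of polyhedra}, J. Differential Geom. 34 (1991).

\bibitem[DJL]{DJL} M. Davis, T. Januszkiewicz, J.-F. Lafont,
{\em 4-dimensional locally CAT(0)-manifolds with no Riemannian smoothings},
Duke Math. J. 161 (2012), 1--28.

\bibitem[KKL]{KKL} M. Kapovich, B. Kleiner, B. Leeb,
{\em Quasi-isometries and the de Rham decomposition}, Topology 37 (1998).

\bibitem[KaL]{KaL} M. Kapovich, B. Leeb,
{\em Quasi-isometries preserve the geometric decomposition of Haken manifolds},
Invent. Math. 128 (1997).

\bibitem[K]{K} B. Kleiner,
{\em The local structure of length spaces with curvature bounded above},
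Math. Z. 231 (1999).

\bibitem[KL]{KL} B. Kleiner, U. Lang,
{\em Higher rank hyperbolicity}, Invent. Math. 221 (2020), 597--664;
arXiv:1810.12994.

\bibitem[LS]{LS} U. Lang, V. Schroeder,
{\em Quasiflats in Hadamard spaces},
Ann. Sci. \'Ecole Norm. Sup. (4) 30 (1997), 339--352.

\bibitem[L]{L} B. Leeb,
{\em A characterization of irreducible symmetric spaces and Euclidean buildings of
higher rank by their asymptotic geometry}, Bonner Math. Schriften 326 (2000).

\bibitem[PS]{PS} P. Papasoglu, E. Swenson,
{\em Boundaries and JSJ decompositions of CAT(0)-groups},
Geom. Funct. Anal. 19 (2009).

\bibitem[Sch]{Sch} R.~E. Schwartz,
{\em The quasi-isometry classification of rank one lattices},
Publ. Math. IH\'ES 82 (1995).

\bibitem[St]{St} S. Stadler,
{\em An obstruction to the smoothability of singular nonpositively curved metrics on
4-manifolds by patterns of incompressible tori},
Geom. Funct. Anal. 25 (2015).

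\end{thebibliography}

\end{document}
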